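# Vacuum gluing from the dominant energy condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that if vacuum initial data can be joined across a bounded connected region by matter obeying the dominant energy condition, strictly somewhere, then they can be joined in vacuum. No smallness is needed, and the dimension $n\ge3$ and the cosmological constant are arbitrary. It follows that only *causal* Killing fields can obstruct perturbative gluing. We also replace the small-charge hypotheses in the obstruction-free gluing theorem of Mao, Oh and Tao by an explicit inequality, whose constant is optimal in dimension three.

## 1. Introduction

### Setting

Fix a manifold $M$ of dimension $n\ge3$, a constant $\Lambda$, and $p\in(n,\infty)$. Norms and integrals use a fixed smooth reference metric. Put
$$\mathcal W=W^{1,p}\times L^p,\qquad \mathcal H^s=H^s\times H^{s-1}.$$

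*Data* are pairs $w=(g,\pi)\in\mathcal W_{\rm loc}$, where $g$ is Riemannian and $\pi^{ij}=k^{ij}-(\operatorname{tr}_gk)g^{ij}$. They are *of class $H^s$*, for $n/2<s\le\infty$, if they also lie in $\mathcal H^s_{\rm loc}$. For every such $s$, we have $\mathcal H^s_{\rm loc}\subset\mathcal W_{\rm loc}$ for some $p>n$.

The constraint map is
$$\Phi(w)=(\mu,\mathcal J)=\Big(\tfrac12\big(R_g-2\Lambda-|\pi|_g^2+\tfrac1{n-1}(\operatorname{tr}_g\pi)^2\big),\ \operatorname{div}_g\pi\Big).$$
Data are *vacuum* if $\Phi(w)=0$. The *dominant energy condition* (DEC) is $\mu\ge|\mathcal J|_g$. Write $L_w=D\Phi(w)$. A *KID* is a solution $\xi=(N,Z)$ of $L_w^*\xi=0$. KIDs of smooth vacuum data correspond to Killing fields of the development [Mo]. Throughout, $\Omega\Subset M$ is connected and open, with smooth and possibly empty boundary.

In the *annular problem*, $\Lambda=0$, $w_0=(\delta,0)$, and
$$M=\{r_0<|x|<r_3\},\qquad \Omega=\{r_1<|x|<r_2\},\qquad 0<r_0<r_1<r_2<r_3 .$$
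Vacuum data $w_0+(h,\pi)$ are given on the two annuli that form $M\setminus\overline\Omega$. A *gluing* is a vacuum extension to $M$. Let $\varepsilon$ and $\varepsilon_s$ be the norms of $(h,\pi)$ on $M\setminus\overline\Omega$ in $\mathcal W$ and $\mathcal H^s$.

The KIDs of $w_0$ have $N$ affine and $Z$ Euclidean Killing. On each annulus fix a smooth radial function $\theta$, equal to $0$ near the inner boundary and to $1$ near the outer one. The *charge* of that annulus is the functional
$$Q(\xi)=\int \mathbb U^i\partial_i\theta,\qquad \mathbb U^i=\tfrac12\big[N(\partial_jh_{ij}-\partial_ih_{jj})-h_{ij}\partial_jN+h_{jj}\partial_iN\big]+\pi^{ij}Z_j .$$
Its components $(E,P,C,J)$ correspond to $N=1$, translations, $N=x^i$ and rotations. Let $\Delta Q$ be the outer charge minus the inner charge. These charges agree with those of [MOT] up to $O(\varepsilon^2)$.

### Previous results

Corvino–Schoen [CS] and Chruściel–Delay [CD] glue data near a background that has no KIDs. In the presence of KIDs they glue modulo a finite-dimensional obstruction. Recent versions of this theory are in [MOT, IMOT, Ma].

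Czimek and Rodnianski [CR] discovered that the nonlinearity can overcome the obstruction near Minkowski space. The strongest spacelike result of this kind that I know is the following. It is also the version applied in [SW].

> **[MOT, Theorem 1.7].** Let $n=3$, $(r_0,\dots,r_3)=(1,2,32,64)$, $s>3/2$ and $\Gamma>1$. There are small constants $\epsilon_o,\mu_o$, depending on $s$ and $\Gamma$, such that a gluing with $\|w-w_0\|^2_{\mathcal H^s}\lesssim\Delta E$ exists if
> $$|\Delta P|<\Delta E<\epsilon_o^2,\quad \frac{\Delta E}{\sqrt{\Delta E^2-|\Delta P|^2}}<\Gamma,\quad |\Delta C|+|\Delta J|<\mu_o\Delta E,\quad \varepsilon_s^2<\mu_o\Delta E .$$

Large-data gluing is known for particular black hole configurations, by characteristic methods; see for example [LY, Cz]. In a related direction, Touati [To] approximated null-dust data on $\mathbb R^3$ by vacuum data. Wan [Wa] approximated metrics of nonnegative scalar curvature by scalar-flat metrics. Those two constructions do not keep the data fixed outside a prescribed region.

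### New results

**Theorem 1 (large data).** Let $w$ be data with $\Phi(w)=(\mu,\mathcal J)\in L^{p/2}$ vanishing outside $\Omega$. Suppose that the DEC holds, and that $\mu-|\mathcal J|_g\ge c>0$ on some nonempty open set. Then there are vacuum data $w_m$, equal to $w$ outside $\overline\Omega$, such that
$$w_m-w\rightharpoonup0\ \text{ in }\mathcal W,\qquad \limsup_m\|w_m-w\|_{\mathcal W}\le K\|\mu\|_{L^{p/2}}^{1/2}.$$
Here $K$ depends only on $n$ and on sup bounds for $g$ and $g^{-1}$ on $\Omega$. If $w$ agrees outside $\overline\Omega$ with data of class $H^s$, where $n/2<s\le\infty$, then the $w_m$ can be taken of class $H^s$.

For example, take $n=3$, $\Lambda=0$, $\pi=0$ and $g=(1-2m(r)/r)^{-1}dr^2+r^2g_{S^2}$, so that $\mu=2m'/r^2$. Schwarzschild data of masses $0\le m_1<m_2$ can therefore be glued smoothly across *any* shell $r_1<r<r_2$ with $r_i>2m_i$.

**Theorem 2 (only causal KIDs obstruct).** Let $w_0$ be smooth vacuum data, and let $U\Subset M$ be a neighbourhood of $\overline\Omega$. Suppose that no nonzero KID on $\Omega$ satisfies $N\ge|Z|_{g_0}$ throughout $\Omega$. Let $w$ be vacuum outside $\overline\Omega$, with $\varepsilon=\|w-w_0\|_{\mathcal W(U)}$ small enough. Then there are vacuum data $w'$, equal to $w$ outside $\overline\Omega$, with $\|w'-w\|_{\mathcal W}\lesssim\sqrt\varepsilon$. They can be taken of class $H^s$ if $w$ is.

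For example, let $\Omega$ lie in a slice of subextremal Kerr and meet the region between the two horizons. All nonzero Killing fields are spacelike there, off the axis. So arbitrary small vacuum perturbations can be glued across $\Omega$, with no condition on their charges.

For the annular problem, let $q_{x,\mathbf v}(\xi)=N(x)+Z(x)\cdot\mathbf v$ be the charge of a particle of unit energy at $x$ with velocity $\mathbf v$. Let $\mathcal C_\rho$ be the convex cone generated by the $q_{x,\mathbf v}$ with $|x|\le\rho$ and $|\mathbf v|\le1$.

**Theorem 3 (annuli).**

(a) For every $\rho\in[0,r_2)$ there is $K$ such that a gluing with $\|w-w_0\|_{\mathcal W}^2\le K\Delta E$ exists whenever
$$\Delta Q-K\varepsilon^2q_{0,0}\in\mathcal C_\rho .$$
It can be taken of class $H^s$ if the given data lie in $\mathcal H^s$.

(b) For every $s\in(n/2,\infty)$ and every compact $\mathcal D\subset\operatorname{int}\mathcal C_{r_2}$ there is $K$ such that a gluing with $\|w-w_0\|^2_{\mathcal H^s}\le K\Delta E$ exists whenever $K\varepsilon_s^2<\Delta E$ and $\Delta Q/\Delta E\in\mathcal D$.

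(c) If $n=3$ and $E>|P|$, then $Q\in\mathcal C_\rho$ if and only if $\mathcal R(Q)\le\rho$, where
$$\mathcal R(Q)^2=\frac{|C|^2}{E^2}+\frac{|J-C\times P/E|^2}{E^2-|P|^2}.$$

In three dimensions the conditions on the charges are thus $\Delta E>|\Delta P|$ and $\mathcal R(\Delta Q)<r_2$. The hypotheses of [MOT] force $\mathcal R(\Delta Q)<\mu_o\sqrt{1+\Gamma^2}$, so (b) and (c) contain their theorem. Part (a) also removes the dependence on $\Gamma$. For instance, if $\Delta C=\Delta J=0$, it requires only $\Delta E\ge|\Delta P|+K\varepsilon^2$.

**Theorem 4 (optimality of the radius).** Let $n=3$. Consider a sequence of gluings with
$$\Delta E>0,\qquad \varepsilon^2=o(\Delta E),\qquad \|w-w_0\|^2_{\mathcal W}=O(\Delta E),\qquad \Delta Q/\Delta E\to Q=(1,P,C,J).$$
Then $|P|\le1$, $|C|\le r_2$, and every unit vector $\mathbf n$ satisfies
$$\mathbf n\cdot(J-C\times P)\le\big(\sqrt{1-|P|^2}+|\mathbf n\cdot P|\big)\sqrt{r_2^2-|C|^2}.\tag{1}$$
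In particular, $\mathcal R(Q)\le r_2$ if $|P|<1$ and $P\cdot J=0$.

So $r_2$ cannot be increased in Theorem 3(b), and the cone is sharp, up to its boundary, wherever $P\cdot J=0$. When $P\cdot J\ne0$, I prove only the weaker necessary condition (1).

### Method

Short gravitational waves act as null dust [Is, Bu], and they were used to change charges in [CR]. Here they replace the matter up to an error that is small in $W^{-1,p}$. The main point is that they also destroy the cokernel of the linearized constraints, *uniformly in the frequency*. The error can therefore be removed without enlarging the support.

## 2. Linear theory

Let $X\subset\mathcal W$ and $Y\subset W^{-1,p}$ be the spaces of perturbations and of sources supported in $\overline\Omega$. Both are reflexive, $Y^*=W^{1,p'}(\Omega)$, and $C_c^\infty(\Omega)$ is dense in $X$. Since $p>n$, the inclusions
$$W^{1,p}(\Omega)\subset C^0(\overline\Omega),\qquad L^{p/2}(\Omega)\subset Y,\qquad Y^*\subset L^{(p/2)'}(\Omega)$$
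are compact.

In a chart, with $A^{ijkl}(g)=g^{ik}g^{jl}-g^{ij}g^{kl}$,
$$\Phi(w)=\big(\tfrac12\partial_i(A^{ijkl}(g)\partial_jg_{kl})-\Lambda,\ \partial_j\pi^{ij}\big)+F(g;\partial g,\pi).\tag{2}$$
Here $F$ is a quadratic form in $(\partial g,\pi)$ with coefficients smooth in $g$. Thus $\Phi$ is smooth from $\mathcal W$ to $W^{-1,p}$ on compact sets. Each of its derivatives is bounded when $\|w\|_{\mathcal W}$ and $\|g^{-1}\|_\infty$ are bounded. It is also smooth from $\mathcal H^s$ to $H^{s-2}$ for $s>n/2$. From now on $L_w$ is regarded as an operator $X\to Y$.

Let $D$ be the reference connection, and put
$$\mathsf P(H,\varpi)=(D_iD_jH^{ij},D_j\varpi^{ij}),\qquad \mathsf A_g(h,\varpi)=(\tfrac12A(g)h,\varpi).$$
The map $\mathsf A_g$ is an isomorphism of $X$. For any $W^{1,p}$ metric $\hat g$, differentiating (2) gives
$$L_w=\mathsf P\mathsf A_{\hat g}+R_1+R_2+R_3.\tag{3}$$
For $u=(h,\varpi)$, the term $R_1u$ is $\frac12D((A(g)-A(\hat g))Dh)$. The term $R_2u$ has the form $D(bh)$ with $b\in L^p$, and $R_3u$ collects the rest. Uniformly on bounded sets as above,
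$$\|R_1u\|_Y\lesssim\|g-\hat g\|_{C^0}\|u\|_X,\qquad \|R_2u\|_Y\lesssim\|h\|_{C^0},\qquad \|R_3u\|_{L^{p/2}}\lesssim\|u\|_X .$$
In particular, $R_2$ and $R_3$ are compact from $X$ to $Y$.

**Lemma 5.** There is a classical pseudodifferential operator $\mathsf S$, of order $-2$ on the scalar component and $-1$ on the vector component, that maps $Y$ to $X$. On $Y$ it satisfies $\mathsf P\mathsf S=I+\mathsf K$, with $\mathsf K$ of order $-1$. Consequently, a bounded sequence $\xi_m\in Y^*$ is precompact if $\mathsf P^*\xi_m$ is precompact.

*Proof.* We localize conic kernels of the type used in [MT, MOT]. Take $\kappa\in C^\infty(S^{n-1})$ with integral one, supported in $\{z^n>0\}$. Set
$$b^i=\kappa(z/|z|)\frac{z^i}{|z|^n},\qquad G^{ij}=z^jb^i,\qquad G^{ij}_l=\delta^i_lb^j+\delta^j_lb^i-\partial_lG^{ij}.$$
Then $\partial_ib^i=\delta_0$ and $\partial_jG^{ij}=b^i$. Hence $\partial_i\partial_jG^{ij}=\delta_0$ and $\partial_jG^{ij}_l=\delta^i_l\delta_0$.

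The last two kernels are symmetric in $i,j$, smooth away from $0$, and homogeneous of degrees $2-n$ and $1-n$. Convolution with them, denoted $G*$, preserves support in $\{x^n\ge0\}$.

Cover $\overline\Omega$ by finitely many charts in which $\overline\Omega$ is either the whole chart or $\{x^n\ge0\}$. Take subordinate cutoffs $\chi_i$ with sum one near $\overline\Omega$, and larger cutoffs $\tilde\chi_i$ equal to one near $\operatorname{supp}\chi_i$. Then $\mathsf Sf=\sum\tilde\chi_i\,G*(\chi_if)$ has the stated properties.

Finally, $\mathsf K$ is compact on $Y$, and $\xi=\mathsf S^*\mathsf P^*\xi-\mathsf K^*\xi$. ∎

Let $L_\flat$ be the linearization at $(\delta,0)$ on the unit ball $B_1$. Then
$$\|\xi\|_{W^{1,p'}(B_1)}\lesssim\|L_\flat^*\xi\|_{X(B_1)^*}+\|\xi\|_{L^1(B_{1/2})}.\tag{4}$$
Otherwise Lemma 5 would produce a nonzero flat KID vanishing on $B_{1/2}$. This is impossible because flat KIDs are affine.

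**Lemma 6 (uniform surjectivity).** Let $w_m-w\rightharpoonup0$ in $X$. Let $\mathcal F$ be the set of strong limits in $Y$ of sequences $L_{w_m}u_m$ with $u_m$ bounded in $X$. Suppose there is a nonempty open $O\subset\Omega$ such that every $\xi\in Y^*$ annihilating $\mathcal F$ vanishes on $O$. Then there is $K$ such that, for all large $m$, every $f\in Y$ equals $L_{w_m}u$ for some $u$ with $\|u\|_X\le K\|f\|_Y$.

*Proof.* Suppose not. By duality, along a subsequence there are $\xi_m\in Y^*$ with
$$\|\xi_m\|=1,\qquad L_{w_m}^*\xi_m\to0,\qquad \xi_m\rightharpoonup\xi.$$
The limit $\xi$ annihilates $\mathcal F$, so it vanishes on $O$. Note that $g_m\to g$ uniformly.

*Step 1: $\xi=0$ on $\Omega$.* Fix $x_0\in\Omega$ and a chart with $g(x_0)=\delta$. Given a ball $B(y,r)$, define data on $B_1$ by
$$\tilde w_m(x)=(g_m(y+rx),\ r\pi_m(y+rx)).$$
Then $\|(\partial\tilde g_m,\tilde\pi_m)\|_{L^p}\lesssim r^{1-n/p}$, uniformly in $m$. So if $B(y,r)$ lies in a small enough neighbourhood of $x_0$ and $m$ is large, $\tilde w_m$ is as close as we wish to $(\delta,0)$ in $\mathcal W(B_1)$. By absorption, (4) then holds with $L_{\tilde w_m}$ in place of $L_\flat$, uniformly in $m$.

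Let $\tilde\xi_m$ be $\xi_m$ times the reference volume density, evaluated at $y+rx$. By scale covariance of (2), $L^*_{\tilde w_m}\tilde\xi_m\to0$. If $\xi=0$ on $B(y,r/2)$, then $\tilde\xi_m\to0$ in $L^1(B_{1/2})$. The estimate then gives $\xi=0$ on $B(y,r)$.

Let $O_*$ be the largest open subset of $\Omega$ on which $\xi=0$. Suppose $x_0\in\Omega\cap\partial O_*$. Take $y\in O_*$ close to $x_0$ and $r=2\operatorname{dist}(y,\partial O_*)$. The last paragraph gives $B(y,r)\subset O_*$, a contradiction. Since $\Omega$ is connected, $O_*=\Omega$.

*Step 2: strong convergence.* Use (3) for $w_m$, with $\hat g=g$.

- $R_1^*\xi_m\to0$, since $g_m\to g$ uniformly.
- $R_3^*\xi_m\to0$, since $\xi_m\to0$ in $L^{(p/2)'}$.
- The functionals $R_2^*\xi_m$ are uniformly bounded for the $C^0$ norm of $h$, so they are precompact in $X^*$.

Thus $\mathsf P^*\xi_m$ is precompact. Lemma 5 gives $\xi_m\to0$ strongly, contradicting $\|\xi_m\|=1$. ∎

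We use **Graves' theorem** [Gr] in the following form. Let $\Psi$ be a $C^2$ map between Banach spaces, defined for $\|u\|<r$, with $\|D^2\Psi\|\le K_2$. Suppose every $f$ has a preimage under $D\Psi(0)$ of norm at most $K_1\|f\|$. If $\|\Psi(0)\|$ is small in terms of $r,K_1,K_2$, then $\Psi$ has a zero $u$ with $\|u\|\le2K_1\|\Psi(0)\|$, and $D\Psi(u)$ is onto.

## 3. Regularity

**Proposition 7.** Let $w_*$ be vacuum data with $L_{w_*}$ onto. Suppose $w_*$ agrees outside $\overline\Omega$ with data of class $H^s$, where $n/2<s\le\infty$. Then $w_*$ is a limit in $w_*+X$ of vacuum data of class $H^s$.

*Proof.* Choose a smooth $\hat g$ close to $g_*$ in $W^{1,p}$ near $\overline\Omega$, and put $\hat{\mathsf S}=\mathsf A_{\hat g}^{-1}\mathsf S$. By (3), $L_{w_*}\hat{\mathsf S}$ is the identity plus a small operator plus a compact operator. It is therefore Fredholm. Since $L_{w_*}$ is onto, there is a finite-dimensional $V\subset C_c^\infty(\Omega)$ with
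$$L_{w_*}(\hat{\mathsf S}Y+V)=Y.$$

By density, there are data $w_l\in w_*+X$ of class $H^s$ with $w_l\to w_*$. Apply Graves' theorem to $(f,v)\mapsto\Phi(w_l+v+\hat{\mathsf S}f)$ on $Y\times V$. We obtain vacuum data arbitrarily close to $w_*$ of the form
$$w=w'+\hat{\mathsf S}f,\qquad w'\text{ of class }H^s,\qquad f=(f^0,\vec f)\in Y.$$

Put $\alpha=1-n/p$. Suppose $f\in H^{\sigma-2}$ with $1\le\sigma<s$; this holds for $\sigma=1$. We show that $f\in H^{\sigma'-2}$ for $\sigma'=\min(s,\sigma+\alpha)$. Iteration then finishes the proof. Since $\hat{\mathsf S}$ is pseudolocal, we may work in a chart near a point of $\overline\Omega$.

Smooth functions $c(g)$ lie in $H^\sigma\cap W^{1,p}$, and $z=(\partial g,\pi)$ lies in $H^{\sigma-1}\cap L^p$. Set $1/q_\pm=1/2\pm1/p$. Sobolev embedding gives
$$H^\sigma\subset H^{\sigma-1,q_-},\qquad H^{\sigma-1,q_+}\subset H^{\sigma-2+\alpha}.$$
The fractional Leibniz rule gives first $c(g)z\in H^{\sigma-1}\cap L^p$, and then $F\in H^{\sigma-1,q_+}$. So both divergence terms in (2) lie in $H^{\sigma-2+\alpha}$. The second equals $\vec f$ modulo $H^{\sigma'-2}$, whence $\vec f\in H^{\sigma'-2}$.

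For the first, let $\mathcal T_a$ denote the paradifferential operator with symbol $a$. We use two standard facts.

- For $0<\alpha<1$ and $\sigma\ge1$, if $a\in H^\sigma\cap C^\alpha$ and $z\in H^{\sigma-1}\cap B^{\alpha-1}_{\infty,\infty}$, then $az-\mathcal T_az\in H^{\sigma-1+\alpha}$ [BCD, §2.8].
- For homogeneous symbols that are $C^\alpha$ in $x$ and smooth in the frequency, $\mathcal T_a\mathcal T_b-\mathcal T_{ab}$ has order $\operatorname{ord}a+\operatorname{ord}b-\alpha$. For smooth symbols, $\mathcal T_a$ is the usual quantization modulo smoothing operators [Bo].

Since $L^p\subset B^{\alpha-1}_{\infty,\infty}$, these facts give $\mathcal T_{\mathfrak m}f^0\in H^{\sigma'-2}$, where
$$\mathfrak m(x,\eta)=-\eta_i\eta_j\big(A(g)A(\hat g)^{-1}\mathsf s(x,\eta)\big)^{ij}.$$
Here $\mathsf s$ is the principal symbol of $\mathsf S$ on the scalar component. We have $-\eta_i\eta_j\mathsf s^{ij}=1$, and $g$ is uniformly close to $\hat g$. So $|\mathfrak m-1|\le\frac12$. Applying $\mathcal T_{1/\mathfrak m}$ gives $f^0\in H^{\sigma'-2}$. ∎

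## 4. Waves and the proof of Theorem 1

Fix data $w=(g,\pi)$. In this section indices are moved with $g$.

A *wave* consists of a chart in $\Omega$, a nonzero linear function $\phi$ of the coordinates, and a smooth amplitude $a$ with compact support in the chart. Its direction is $\nu=d\phi/|d\phi|_g$. By Gram–Schmidt, complete $\nu$ to a $g$-orthonormal $W^{1,p}$ coframe $\nu,\vartheta_2,\dots,\vartheta_n$. Put
$$e=(\vartheta_2\otimes\vartheta_2-\vartheta_3\otimes\vartheta_3)/\sqrt2.$$
Then $|e|_g=1$, $\operatorname{tr}_ge=0$ and $e(\nu,\cdot)=0$.

Given finitely many waves, indexed by $\gamma$, multiply their phases by successive powers of a large constant. This leaves the directions unchanged. It ensures that $d(\phi_\gamma\pm\phi_{\gamma'})\ne0$ on common supports when $\gamma\ne\gamma'$. Define
$$v_\lambda[a]=\sum_\gamma\sqrt2\,a_\gamma\Big(\frac{2\sin\lambda\phi_\gamma}{\lambda|d\phi_\gamma|_g}\,e_\gamma,\ \cos(\lambda\phi_\gamma)\,e_\gamma\Big),\qquad T[a]=\sum_\gamma a_\gamma^2\,(1,\nu_\gamma).$$

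**Lemma 8.** As $\lambda\to\infty$, we have $v_\lambda[a]\rightharpoonup0$ in $X$ and $\limsup\|v_\lambda[a]\|_X\lesssim\|\sum|a_\gamma|\|_{L^p}$. The constant depends only on sup bounds for $g^{\pm1}$. Moreover,
$$\Phi(w+v_\lambda[a])-\Phi(w)\to-T[a]\quad\text{strongly in }Y.\tag{5}$$
If $a$ ranges over a finite-dimensional space of amplitudes with these supports, then (5) holds in $C^\infty_{\rm loc}$ with respect to $a$.

*Proof.* Write $v_\lambda=(h,\varpi)$. Then $h\to0$ uniformly, and in any chart
$$(\partial h,\varpi)=\sum_\gamma\sqrt2\,a_\gamma\cos(\lambda\phi_\gamma)\,(2\nu_\gamma\otimes e_\gamma,\ e_\gamma)+o_{L^p}(1).$$
This gives the first two claims.

Consider the divergence terms in (2). Since $A^{ijkl}(g)\nu_je_{kl}=0$,
$$A(g+h)\partial(g+h)-A(g)\partial g\to0\quad\text{in }L^p.$$
Since $e^{ij}\partial_j\phi=0$,
$$\partial_j\varpi^{ij}=\sum_\gamma\sqrt2\cos(\lambda\phi_\gamma)\,\partial_j(a_\gamma e_\gamma^{ij})\rightharpoonup0\quad\text{in }L^p.$$
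So the changes in both divergence terms tend to zero in $W^{-1,p}$.

The quadratic term is bounded in $L^{p/2}$. By the Riemann–Lebesgue lemma, its change converges weakly in $L^{p/2}$, and hence strongly in $Y$, to
$$\sum_\gamma a_\gamma^2\,F(g;2\nu_\gamma\otimes e_\gamma,e_\gamma).$$

To evaluate this at a point, make a linear change of coordinates so that $g=\delta$ and $\nu=dx^1$. Consider the model data with metric $\exp(2x^1e)$ and $\pi=e$, where $e$ is constant and $\Lambda=0$. Both divergence terms in (2) vanish for this model. At $x^1=0$ it has
$$R=-|e|^2=-1,\qquad |\pi|^2=1,\qquad \operatorname{tr}\pi=0,\qquad (\operatorname{div}\pi)^i=\Gamma^i_{jk}e^{jk}=-\delta^i_1.$$
Thus $F(g;2\nu\otimes e,e)=-(1,\nu)$, which proves (5).

All $a$-derivatives of the left side of (5) are locally bounded, uniformly for large $\lambda$. Pointwise convergence and interpolation therefore give convergence of all derivatives. ∎

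**Proof of Theorem 1.** Put $T=\Phi(w)$.

*Step 1: control waves.* Choose a coordinate ball on which $\mu-|\mathcal J|_g\ge c$. Choose a smooth $a_0$ supported in it, with $2na_0^2\le c$ and $a_0>0$ on a smaller ball $O$.

The *control waves* are the $2n$ waves with amplitude $a_0$ and phases $\pm x^1,\dots,\pm x^n$. Call their directions $\pm\nu_i$. They contribute $(2na_0^2,0)$ to $T[a]$. The remainder $T'=T-(2na_0^2,0)=(\mu',\mathcal J)$ still obeys the DEC.

*Step 2: approximating the remainder.* We claim that $T'$ is an $L^{p/2}$ limit of sources $T[a]$ with at most two amplitudes nonzero at each point.

By approximating $\mathcal J$ and $\mu'-|\mathcal J|_g\ge0$ separately, we may assume that $T'$ is continuous with compact support in $\Omega$. Cover its support, up to a set of small measure, by finitely many small disjoint balls in a fixed finite atlas. On a ball with centre $y$, choose a linear $\phi$ with $\mathcal J(y)=|\mathcal J(y)|\,\nu(y)$. Use the two waves with phases $\pm\phi$ and amplitudes
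$$\chi\sqrt{(\mu'(y)\pm|\mathcal J(y)|)/2},$$
where $\chi$ is a cutoff equal to one on most of the ball. The claim follows by uniform continuity.

Adding the control waves gives amplitudes $a^m$ with $T[a^m]\to T$ in $L^{p/2}$, of which at most $2n+2$ are nonzero at each point. Therefore
$$\limsup_m\Big\|\sum_\gamma|a^m_\gamma|\Big\|_{L^p}\le\sqrt{2n+2}\,\|\mu\|_{L^{p/2}}^{1/2}.$$

*Step 3: choosing frequencies.* Fix a sequence $\psi_l$ dense in $C_c^\infty(O)$. Let $\dot a$ be the variation of one control amplitude by $\psi_l$. For fixed $m$, Lemma 8 gives
$$L_{w+v_\lambda[a^m]}\,v_\lambda[\dot a]\to-2a_0\psi_l\,(1,\pm\nu_i),\qquad \limsup_\lambda\|v_\lambda[\dot a]\|_X\lesssim\|\psi_l\|_{L^p}.$$

Choose $\lambda_m$ so large that these statements for all $l\le m$, and the conclusions of Lemma 8 for $a^m$, hold up to an error $1/m$. For weak convergence we use a metric that induces the weak topology on bounded subsets of $X$. Put $\tilde w_m=w+v_{\lambda_m}[a^m]$. Then $\tilde w_m-w\rightharpoonup0$, the required norm bound holds, and $\Phi(\tilde w_m)\to0$ in $Y$.

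*Step 4: correction.* The set $\mathcal F$ of Lemma 6 contains every $a_0\psi_l(1,\pm\nu_i)$. If $(N,Z)$ annihilates these, then $N\pm Z(\nu_i)=0$ on $O$ for all $i$. Hence $(N,Z)=0$ on $O$.

Lemma 6 and Graves' theorem now give $u_m\to0$ in $X$ such that $\tilde w_m+u_m$ is vacuum and $L_{\tilde w_m+u_m}$ is onto. Proposition 7 supplies the regularity. ∎

## 5. Perturbative gluing and the proof of Theorem 2

Let $w_0$ be smooth vacuum data, and put $L_0=L_{w_0}$ and $\Phi_2(u)=\frac12D^2\Phi(w_0)(u,u)$. If $\|w-w_0\|_{\mathcal W(U)}\lesssim\varepsilon$ and $u\in X$ is small, then
$$\Phi(w+u)=\Phi(w)+L_0u+\Phi_2(u)+O_Y(\varepsilon\|u\|+\|u\|^3).\tag{6}$$

With $\mathsf S_0=\mathsf A_{g_0}^{-1}\mathsf S$, we have $L_0\mathsf S_0=I+\mathsf K_0$, where $\mathsf K_0$ has order $-1$. So $\mathcal K=\ker L_0^*$ has finite dimension $d$. The range of $L_0$ is the kernel of the restriction map $\Pi:Y\to\mathcal K^*$.

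Choose $f_1,\dots,f_d\in C_c^\infty(\Omega)$ such that the $\Pi f_i$ form a basis of $\mathcal K^*$. As in Section 3, there is a finite-dimensional $V\subset C_c^\infty(\Omega)$ such that
$$(f',v,c)\mapsto L_0(\mathsf S_0f'+v)+\sum c_if_i$$
maps $Y\times V\times\mathbb R^d$ onto $Y$. This map is Fredholm, so it has a bounded right inverse. We obtain a bounded operator $\mathsf G:Y\to X$ with
$$f-L_0\mathsf Gf\in\operatorname{span}(f_i).$$
In particular, $L_0\mathsf Gf=f$ when $\Pi f=0$.

Suppose $\mathcal H^s\subset\mathcal W$. If $f\in H^{s-2}$, then $f'=f-\mathsf K_0f'+(\text{smooth})$ lies in $H^{s-2}$ by iteration. By the closed graph theorem, $\mathsf G$ is also bounded from $Y\cap H^{s-2}$ to $X\cap\mathcal H^s$.

Now let $w$ be near $w_0$ and vacuum outside $\overline\Omega$, and let $T\in Y$ be small. The contraction $u\mapsto-\mathsf G(\Phi(w+u)-L_0u-T)$ has a fixed point $u\in X$, depending continuously on $w$. It satisfies
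$$\Phi(w+u)-T\in\operatorname{span}(f_i),\qquad \|u\|\lesssim\|\Phi(w)-T\|.\tag{7}$$
The same holds in the norms of $\mathcal H^s$ and $H^{s-2}$.

**Proposition 9.** For every $B$ there are $K_0,\varepsilon_0>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, and let $w$ be vacuum outside $\overline\Omega$ with $\|w-w_0\|_{\mathcal W(U)}\le B\varepsilon$. Suppose $T=(\mu,\mathcal J)\in L^\infty(\Omega)$ satisfies
$$|\mathcal J|_{g_0}+K_0\varepsilon^2\le\mu\le B\varepsilon\ \text{ on }\Omega,\qquad |\Pi\Phi(w)-\Pi T|\le B\varepsilon^2 .$$
Then there are vacuum data $w'\in w+X$ with $\|w'-w\|_{\mathcal W}\lesssim_B\|\mu\|_\infty^{1/2}$. They can be taken of class $H^s$ if $w$ is.

*Proof.* By (7), $\Phi(w+u)=T+\sum c_if_i$ with $\|u\|=O_B(\varepsilon)$. Applying $\Pi$ to (6) gives $c=O_B(\varepsilon^2)$.

The metric of $w+u$ differs from $g_0$ by $O_B(\varepsilon)$ in $C^0$. This changes $|\mathcal J|$ by $O_B(\varepsilon^2)$. So for large $K_0$, the data $w+u$ obey the DEC with margin $\varepsilon^2$ on $\Omega$. Apply Theorem 1 to them, and note that $\varepsilon\le\|\mu\|_\infty^{1/2}$. ∎

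**Proof of Theorem 2.** Consider the convex cone
$$\{\Pi T:\ T\in L^\infty(\Omega),\ \mu\ge|\mathcal J|_{g_0}\}\subset\mathcal K^*.$$
If it were not all of $\mathcal K^*$, some nonzero $\xi\in\mathcal K$ would be nonnegative on it. That would mean $N\ge|Z|_{g_0}$ on $\Omega$, which is excluded.

By representing a basis of $\mathcal K^*$ and its negatives, we see that every $q\in\mathcal K^*$ equals $\Pi T'$ for a DEC source with $\|T'\|_\infty\lesssim|q|$. Take
$$q=\Pi\Phi(w)-\varepsilon\,\Pi(1_\Omega,0)=O(\varepsilon).$$
For small $\varepsilon$, Proposition 9 applies to $T=T'+\varepsilon(1_\Omega,0)$. ∎

## 6. Proof of Theorem 3

Extend the given data to $M$ by Stein's extension operator, and call the result $w$. Then $\|w-w_0\|_{\mathcal W}\lesssim\varepsilon$ and $\|w-w_0\|_{\mathcal H^s}\lesssim\varepsilon_s$.

Let $\chi$ equal $\theta$ on the inner annulus, $1$ on $\overline\Omega$, and $1-\theta$ on the outer annulus. For a flat KID $\xi$ we have $\xi\cdot D\Phi(w_0)(w-w_0)=\partial_i\mathbb U^i$. Pairing $\Phi(w)$ with $\chi\xi$ and integrating by parts gives, for small $\varepsilon$,
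$$\Pi\Phi(w)=\Delta Q+O(\varepsilon^2).\tag{8}$$
Also, $|\Delta Q|\lesssim\varepsilon$ always holds, since the charges are linear.

**(a)** The hypothesis gives $K\varepsilon^2\le\Delta E\lesssim\varepsilon$. So $\varepsilon$ is small when $K$ is large. We may assume $\varepsilon>0$ and $\rho>r_1$.

The charge $q_{x,\mathbf v}$ is affine in $x$, so $\mathcal C_\rho$ is generated by particles with $|x|=\rho$. Spread each such particle uniformly over the ball about $x$ of radius $\min(\rho-r_1,r_2-\rho)$. This does not change its charge. Hence every $q\in\mathcal C_\rho$ equals $\Pi T_q$ for a DEC source in $\Omega$ with $\|T_q\|_\infty\lesssim E(q)$.

By symmetry, $\Pi(1_\Omega,0)=|\Omega|\,q_{0,0}$. Take $q=\Delta Q-K\varepsilon^2q_{0,0}$ and
$$T=T_q+K\varepsilon^2|\Omega|^{-1}(1_\Omega,0).$$
Then $\Pi T=\Delta Q$ and $\|T\|_\infty\lesssim\Delta E\lesssim\varepsilon$, with constants independent of $K$. By (8), Proposition 9 applies once $K$ is large.

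**(b)** Choose $p>n$ with $\mathcal H^s\subset\mathcal W$. The charges $\Pi T[a]$ of finite families of waves on $w_0$, in Cartesian charts, form a convex cone. Its closure contains $q_{x,\mathbf v}$ for $|x|=r_2$ and $|\mathbf v|=1$, and these generate $\mathcal C_{r_2}$. By convexity, the cone itself contains $\operatorname{int}\mathcal C_{r_2}$.

After splitting $\mathcal D$ into finitely many compact pieces, we may therefore assume that
$$\mathcal D\subset\Big\{\sum y_iq_i:\ y_i>0\Big\},$$
where $q_i=\Pi T[a^i]$, $1\le i\le d$, is a basis of $\mathcal K^*$. Let $\mathcal Y\subset(0,\infty)^d$ be a compact neighbourhood of the set of coordinates of points of $\mathcal D$.

Regard the $d$ families as one family of waves. For $y\in\mathcal Y$ put
$$v_y=\sum_i\sqrt{y_i}\,v_\lambda[a^i],\qquad \tilde v_y=v_y-\mathsf GL_0v_y .$$
Then $\tilde v_y\in X\cap\mathcal H^s$ and $L_0\tilde v_y=0$. Take one and two derivatives of (5) at $a=0$. As $\lambda\to\infty$, this gives $L_0v_y\to0$ in $Y$ and
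$$\Pi\Phi_2(\tilde v_y)\to-\sum y_iq_i,$$
uniformly on $\mathcal Y$. Fix a large $\lambda$. Constants may now depend on it.

Put $t=\sqrt{\Delta E}$. Since $K\varepsilon_s^2<t^2\lesssim\varepsilon_s$, both $\varepsilon_s/t$ and $t$ are $O(K^{-1/2})$. Apply the $\mathcal H^s$ version of (7) to $w+t\tilde v_y$, with $T=0$. We obtain data
$$w_y=w+t\tilde v_y+u_y,\qquad \|u_y\|_{\mathcal H^s}\lesssim\varepsilon_s+t^2,\qquad \Phi(w_y)\in\operatorname{span}(f_i).$$
By (6) and (8),
$$t^{-2}\,\Pi\Phi(w_y)=\frac{\Delta Q}{\Delta E}+\Pi\Phi_2(\tilde v_y)+O(\varepsilon_s/t+t)=\frac{\Delta Q}{\Delta E}-\sum y_iq_i+\mathrm{err}(y).$$

The error is continuous in $y$. It is uniformly as small as we wish if first $\lambda$ and then $K$ are large. Apply Brouwer's theorem on a ball of fixed radius about the coordinates of $\Delta Q/\Delta E$. It gives $y$ with $\Pi\Phi(w_y)=0$. Then $\Phi(w_y)=0$ and $\|w_y-w_0\|_{\mathcal H^s}\lesssim t$.

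**(c)** Normalize $E=1$ and put $\Sigma=J-C\times P$. Membership in $\mathcal C_\rho$ means that
$$Q=\mathbb E\,(1,\mathbf v,x,x\times\mathbf v)$$
for a finitely valued random pair with $|x|\le\rho$ and $|\mathbf v|\le1$. In that case $\Sigma=\mathbb E[(x-C)\times(\mathbf v-P)]$. Cauchy–Schwarz gives
$$|\Sigma|^2\le(\rho^2-|C|^2)(1-|P|^2),$$
which is $\mathcal R\le\rho$. For $P=C=0$ this is Møller's bound on the size of a spinning body [Mø].

Conversely, suppose $\mathcal R\le\rho$. If $\Sigma=0$, then $Q=q_{C,P}$. Otherwise choose $y\perp u$ with $y\times u=\Sigma$ and $|u|^2=1-|P|^2$. Then $|y|^2=\mathcal R^2-|C|^2$.

A half turn of $(y,u)$ about $\Sigma$ reverses the sign of $C\cdot y/|y|^2-P\cdot u/|u|^2$. So, after a suitable rotation, the two quotients have a common value $\beta$.

The two roots of $\zeta^2+2\beta\zeta=1$ have opposite signs. Let $\zeta$ be the mean-zero random variable taking these two values, so that $\mathbb E\zeta^2=1$. The pair $x=C+\zeta y$, $\mathbf v=P+\zeta u$ has $|x|=\mathcal R$ and $|\mathbf v|=1$, and it represents $Q$. ∎

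## 7. Proof of Theorem 4

*Step 1: reduction to a linear wave.* Put $t^2=\Delta E$. Since $t^2\lesssim\varepsilon=o(t)$, we have $t\to0$. Write the gluing as the Stein extension plus $u\in X$, where $\|u\|=O(t)$. By (6) and (8),
$$L_0u=o(t),\qquad \Delta Q=-\Pi\Phi_2(u)+o(t^2).$$
So $v=(u-\mathsf GL_0u)/t$ satisfies $L_0v=0$ and $-\Pi\Phi_2(v)\to Q$.

Mollification preserves the equation $L_0v=0$, and the conclusions of the theorem are closed conditions. It therefore suffices to prove them, with $b$ in place of $r_2$, when
$$Q=-\Pi\Phi_2(v),\qquad E(Q)=1,$$
and $v=(h,\varpi)$ is a smooth solution of $L_0v=0$ supported in $\{|x|\le b\}$.

*Step 2: removing the gauge.* Projecting in Fourier space and using $L_0v=0$, write
$$h=\bar h+\mathcal L_V\delta,\qquad \varpi=\bar\varpi+\nabla^2f-(\Delta f)\delta,$$
where $\bar h$ and $\bar\varpi$ are trace-free and divergence-free (TT). The multipliers involved are homogeneous. Hence $\bar h,\bar\varpi=O(|x|^{-3})$, $V=O(|x|^{-2})$ and $f=O(|x|^{-1})$, with one more power of decay for each derivative. This justifies the integrations by parts below. We claim that
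$$Q(N,Z)=\frac12\int \Big(N\big(|\bar\varpi|^2+\tfrac14|\nabla\bar h|^2\big)+\bar\varpi\cdot\mathcal L_Z\bar h\Big).\tag{9}$$

Since $L_0v=0$, we may compute the second-order terms using $dV_g$ in place of $dx$. Let $\mathcal B$ be the Hessian at $\delta$ of $\int NR_g\,dV_g$. Primes will denote linearizations at $\delta$.

The first variation of this functional at $g$ along $\mathcal L_Vg$ is $-\int V(N)R_g\,dV_g$. Hence $\mathcal B(h_1,\mathcal L_V\delta)=0$ whenever $R'(h_1)=0$. The general first variation is
$$\int\big(-N(\mathrm{Ric}-\tfrac12Rg)+\nabla^2N-(\Delta N)g\big)\cdot h\,dV_g.$$
Differentiating it gives
$$\mathcal B(h,h)=\mathcal B(\bar h,\bar h)=\int\Big(\tfrac12N\Delta\bar h_{ij}-\Gamma'(\bar h)^l_{ij}\,\partial_lN\Big)\bar h_{ij}=-\frac12\int N|\nabla\bar h|^2 .$$
Its contribution to $Q$ is $-\mathcal B/4$.

Next, $\varpi-\frac12(\operatorname{tr}\varpi)\delta=\bar\varpi+\nabla^2f$. Every divergence-free symmetric $\varpi_1$ with the above decay satisfies $\int N\varpi_1\cdot\nabla^2f=0$. So
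$$\int N\big(|\varpi|^2-\tfrac12(\operatorname{tr}\varpi)^2\big)=\int N|\bar\varpi|^2.$$

Finally, the identity $\int g(Z,\operatorname{div}_g\pi)\,dV_g=-\frac12\int\pi\cdot\mathcal L_Zg\,dV_g$ gives $Q(0,Z)=\frac12\int\varpi\cdot\mathcal L_Zh$. The gauge terms drop out, because $\mathcal L_Z\mathcal L_V\delta=\mathcal L_{[Z,V]}\delta$ and $\mathcal L_Z\bar h$ is TT. This proves (9).

*Step 3: Cauchy–Schwarz in frequency space.* Use the unitary Fourier transform, with variable $\eta=|\eta|\omega$. Put
$$\mathsf p=\widehat{\bar\varpi},\qquad \mathsf q=\tfrac12|\eta|\widehat{\bar h},\qquad \mathsf a=(\mathsf p+i\mathsf q)/\sqrt2 .$$
These are trace-free symmetric tensors tangent to the spheres $|\eta|=\text{const}$.

Let $\mathcal X=i\nabla^\top$, where $\nabla^\top$ is the $\eta$-gradient followed by tangential projection of the two tensor indices. Let $*$ rotate one index by a right angle in the tangent plane. With a suitable orientation,
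$$\mathcal L_{\mathbf n\times\eta}\,\mathsf a=(\mathbf n\times\eta)\cdot\nabla^\top\mathsf a+2(\mathbf n\cdot\omega)\,{*}\mathsf a .$$
Put $\mathsf H=-2i|\eta|^{-1}{*}$, and write $\langle\mathcal O\rangle=\operatorname{Re}\int\overline{\mathsf a}\cdot\mathcal O\mathsf a$. Since $\bar h$ and $\bar\varpi$ are real, Plancherel's theorem turns (9) into
$$\|\mathsf a\|^2=1,\quad P=\langle\omega\rangle,\quad C=\langle\mathcal X\rangle,\quad \mathbf n\cdot J=\big\langle(\omega\times\mathbf n)\cdot\mathcal X+(\mathbf n\cdot\omega)\mathsf H\big\rangle .$$
Consequently,
$$\mathbf n\cdot(J-C\times P)=\big\langle((\omega-P)\times\mathbf n)\cdot(\mathcal X-C)+\mathbf n\cdot(\omega-P)\,\mathsf H\big\rangle+(\mathbf n\cdot P)\langle\mathsf H\rangle .$$

Define $I(\mathsf a)=\|\nabla^\top\mathsf a\|^2+4\||\eta|^{-1}\mathsf a\|^2$. Then
$$\langle|\omega-P|^2\rangle=1-|P|^2,\qquad \|(\mathcal X-C)\mathsf a\|^2+\|\mathsf H\mathsf a\|^2=I(\mathsf a)-|C|^2 .$$
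By Cauchy–Schwarz, all three inequalities of the theorem follow once we show that $I(\mathsf a)\le b^2$.

*Step 4: using the support.* By reality, $I(\mathsf a)=\frac12(I(\mathsf p)+I(\mathsf q))$, and the same holds for the squared $L^2$ norm.

As in [RW], expand $\mathsf p$ and $\mathsf q$ in the orthonormal tensor harmonics
$$Y^E_{\ell m}=c_\ell(\nabla_{S^2}^2Y_{\ell m})^{\text{trace-free}},\qquad Y^B_{\ell m}=*Y^E_{\ell m},\qquad \ell\ge2.$$
The operator $-\Delta_{S^2}$ has eigenvalue $\ell(\ell+1)-4$ on both. Therefore
$$I(\mathsf p)+I(\mathsf q)=\sum\|\nabla\varphi\|^2,\qquad \|\mathsf p\|^2+\|\mathsf q\|^2=\sum\|\varphi\|^2.$$
Here $\varphi$ runs over the scalar functions $\mathsf p^{E,B}_{\ell m}(|\eta|)Y_{\ell m}(\omega)$ and $\mathsf q^{E,B}_{\ell m}(|\eta|)Y_{\ell m}(\omega)$.

The TT tensors
$$\Delta\bar h=-2\,\mathrm{Ric}'(h),\qquad \operatorname{curl}\bar\varpi=\operatorname{curl}\big(\varpi-\tfrac12(\operatorname{tr}\varpi)\delta\big)$$
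are supported in $\{|x|\le b\}$, and so are their curls. For any such tensor $W$, the Fourier transform of $x^ix^jW_{ij}$ is
$$-|\eta|^{-2}\operatorname{div}_{S^2}\operatorname{div}_{S^2}\widehat W.$$
The double divergence kills $Y^B_{\ell m}$ and sends $Y^E_{\ell m}$ to a nonzero multiple of $Y_{\ell m}$. The curl acts as $\pm i|\eta|*$. Projection onto a spherical harmonic commutes with the Fourier transform and preserves support in the ball.

Applying these facts to the four tensors shows that each of
$$|\eta|^{-1}\mathsf q^E_{\ell m}Y_{\ell m},\qquad \mathsf q^B_{\ell m}Y_{\ell m},\qquad |\eta|^{-1}\mathsf p^B_{\ell m}Y_{\ell m},\qquad \mathsf p^E_{\ell m}Y_{\ell m}$$
is the transform of a smooth function $u$ supported in the ball. So each $\varphi$ is either $\hat u$ or $|\eta|\hat u$. In the first case,
$$\|\nabla\varphi\|=\||x|u\|\le b\|\varphi\|.$$
In the second case, integration by parts gives
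$$\|\nabla\varphi\|^2=\||x|\nabla u\|^2-2\|u\|^2\le b^2\|\varphi\|^2 .$$
Summing gives $I(\mathsf a)\le b^2$.

Finally, if $P\cdot J=0$, then $J-C\times P$ is orthogonal to $P$. Taking $\mathbf n$ along this vector in (1) gives $\mathcal R(Q)\le r_2$. ∎

**Every normalized charge occurs.** Given $Q$ with $E(Q)=1$, take $f\in C_c^\infty(\Omega)$ with $\Pi f=Q$. Apply (7) with $w=w_0$ and $T=\tau f$ on a large ball containing $\overline M$, choosing the $f_i$ supported outside $\overline M$. The resulting data are vacuum on both annuli. They have $\varepsilon_s=O(\tau)$ and $\Delta Q=\tau Q+O(\tau^2)$. If $Q$ violates the inequalities of Theorem 4, then for small $\tau$ these data have no gluing of size $O(\sqrt{\Delta E})$. So Theorem 3(b) is false in dimension three with any radius larger than $r_2$.
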